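# Approximation by C\*-algebras with the Lifting Property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely generated unital C\*-algebra which has no nonzero homomorphism to any ultraproduct of C\*-algebras with the local lifting property. This solves the embedding problem of Goldbring and Sinclair in the negative. It follows that a separable C\*-algebra need not be an inductive limit of algebras with the local lifting property, and we give an exact example as well. In contrast, every separable suspension is an inductive limit of algebras with the lifting property. Consequently E-theory has a Milnor sequence in terms of Kasparov groups, and the lifting property does not imply the Universal Coefficient Theorem.

## 1. Introduction

In [21] Schochet studies $KK_1(A,B)$ as a topological quotient of the space of semisplit extensions. Under bootstrap hypotheses the closure of zero is a $\varprojlim^1$ group, obtained by approximating the first variable by simpler algebras. Beyond the nuclear case extensions need not be semisplit. The algebras all of whose extensions are semisplit are those with Kirchberg's *lifting property* (LP), and a larger class has the *local lifting property* (LLP) [12]. This paper determines whether an arbitrary first variable can be approximated by such algebras.

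There is evidence that it can. Cones [14], contractible algebras [23], and $C^*(F_n\times F_n)$ [6] are inductive limits of algebras with the LP. A much weaker form of approximation was proposed by Goldbring and Sinclair [7], who asked whether every separable C\*-algebra embeds in an ultrapower of an algebra with the LLP. With "nuclear" in place of "LLP" this is Kirchberg's embedding problem, to which a counterexample was given recently in [17]. Our main result extends that conclusion from nuclear algebras to all algebras with the LLP.

**Theorem 5.3.** *There is a nonzero finitely generated unital C\*-algebra $A$ such that every \*-homomorphism from $A$ to an ultraproduct of C\*-algebras with the LLP is zero.*

Thus no C\*-algebra containing $A$ is an inductive limit of algebras with the LLP. Exact algebras embed in nuclear ones, but they too can fail to be such limits (Theorem 6.2). One suspension removes the obstruction.

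**Theorem 7.1.** *For every separable C\*-algebra $D$, the suspension $SD$ is an inductive limit of separable C\*-algebras with the LP, with surjective connecting maps.*

From this we obtain a separable C\*-algebra with the LP which does not satisfy the Universal Coefficient Theorem (UCT) of [19]. The UCT problem for nuclear algebras is not settled here.

The proof of Theorem 5.3 uses two sequences of finite-dimensional representations of a Kazhdan group whose characters have the same limit. The relations of $A$ force the whole first sequence to occur in any approximate representation of $A$, and they exclude the whole second sequence. Both facts are proved by induction along the sequence, and the spectral gap keeps the errors from accumulating. An algebra with the LLP cannot separate two such sequences.

The paper is organized as follows. Section 2 collects facts about liftings. In §3 we introduce the group and its representations, and in §4 we define $A$ and carry out the two inductions. The main theorem is proved in §5 and applied to inductive limits in §6. Section 7 treats suspensions, the Milnor sequence, and the UCT. The origins of the methods are described in Remarks 5.4 and 7.4.

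We abbreviate "unital completely positive" to ucp. Ultraproducts of C\*-algebras are norm ultraproducts, and "almost all" refers to the ultrafilter. Group representations are unitary. We write $\operatorname{tr}$ for a normalized trace, $\|\cdot\|_{\rm tr}$ for its 2-norm, and $\|\cdot\|_2$ for the unnormalized Hilbert–Schmidt norm.

## 2. Liftings

In this section we recall the definitions and record two elementary facts.

A unital C\*-algebra $P$ has the LP if every ucp map from $P$ to a quotient $B/J$ of a unital C\*-algebra has a ucp lifting to $B$. It has the LLP if every such map has a ucp lifting on each finite-dimensional operator system in $P$. A nonunital algebra has either property if its unitalization does. For the LP one may equivalently use completely positive contractions.

Separable nuclear algebras have the LP [5], and so does $C^*(F_\infty)$ [13]. We shall use Arveson's theorem [1]: for separable $P$, the liftable maps $P\to B/J$ form a closed set for pointwise norm convergence.

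**Proposition 2.1.**

1. *If $P$ has the LLP and $p\in P$ is a nonzero projection, then $pPp$ has the LLP.*
2. *If $P$ is separable and has the LP, then every ideal of $P$ has the LP.*

*Proof.* (1) Let $\psi:pPp\to B/J$ be ucp and let $E\subseteq pPp$ be a finite-dimensional operator system. The map $a\mapsto\psi(pap)$ is ucp on the unitalization of $P$. Lift it on $E+\mathbb C1$ to a ucp map $\psi'$. If $f$ is a state of $pPp$, then $a\mapsto\psi'(a)+f(a)(1-\psi'(p))$ is a ucp lifting of $\psi|_E$.

(2) Let $(e_n)$ be an approximate unit of the ideal, and let $\psi$ be a completely positive contraction from the ideal to $B/J$. The maps $a\mapsto\psi(e_nae_n)$ are defined on $P$, hence liftable, and they converge to $\psi$ on the ideal. Apply Arveson's theorem. ∎

**Proposition 2.2.** *Let $D=\varinjlim P_k$, with canonical maps $\iota_k:P_k\to D$, and let $\omega$ be an ultrafilter containing every tail of the index set. There is an embedding $\Phi:D\to\prod_\omega P_k$ such that $\lim_\omega\iota_k(a_k)=a$ whenever $(a_k)$ represents $\Phi(a)$.*

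*Proof.* For $a\in P_j$, send $\iota_j(a)$ to the family of images of $a$ in the $P_k$, $k\ge j$. Their norms converge to $\|\iota_j(a)\|$. So this is a well-defined isometric \*-homomorphism on a dense subalgebra. The last assertion holds on that subalgebra and extends by continuity. ∎

## 3. Two Sequences of Representations

In this section we describe the group and two operations on its representations.

Let $R=\mathbb F_2[x]$, put $y=x+1$, and let
$$\Gamma=R^3\rtimes SL_3(R).$$
This is a lattice in $K^3\rtimes SL_3(K)$, where $K=\mathbb F_2((x^{-1}))$, so it has property (T) [2, 1.4.16 and 1.7.1]. Fix a finite symmetric generating set $W$ containing the identity $e$, and put
$$h=\frac1{|W|}\sum_{g\in W}g\in\mathbb C\Gamma .$$
By property (T) there is a constant $c<1$ such that
$$\|\sigma(h)\|\le c\quad\text{whenever $\sigma$ has no nonzero invariant vector.}\tag{3.1}$$
If $\sigma$ has a nonzero invariant vector, then $\|\sigma(h)\|=1$.

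For $f\in R$ let $\Gamma_f$ be the kernel of reduction modulo $f$. A representation has *level $f$* if it is trivial on $\Gamma_f$.

The ring endomorphism $y\mapsto y^3$ of $R$ induces an injective endomorphism $\theta$ of $\Gamma$. The first operation is $\sigma\mapsto\sigma\theta$.

The subgroup $\Lambda=xR^3\rtimes SL_3(R)$ has index 8, and $\alpha(xv,a)=(v,a)$ defines an isomorphism $\Lambda\to\Gamma$. The second operation is
$$I\sigma=\operatorname{Ind}_\Lambda^\Gamma(\sigma\alpha).$$
Explicitly, choose coset representatives $\gamma_1,\dots,\gamma_8$, write $g\gamma_i=\gamma_{g\cdot i}\,l$ with $l\in\Lambda$, and put $g|_i=\alpha(l)$. Then
$$I\sigma(g)=\sum_{i=1}^8\sigma(g|_i)\otimes e_{g\cdot i,\,i}.\tag{3.2}$$

The group $\Gamma$ acts affinely on $X_n=(R/x^nR)^3$, and reduction gives an inclusion of representations $\ell^2(X_{n-1})\subset\ell^2(X_n)$. For $n\geq1$ let $\pi_n$ be the orthogonal complement. Let $\rho_m$ be the regular representation of the finite group $\Gamma/\Gamma_{y^m}$, regarded as a representation of $\Gamma$.

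**Proposition 3.3.**

1. *Each $\pi_n$ is irreducible, and $I\pi_n\cong\pi_{n+1}$.*
2. *If $3^j\ge m$, then $\rho_m\theta^j$ has level $y$.*
3. *If $g\ne e$, then $\operatorname{tr}\pi_n(g)\to0$ and $\operatorname{tr}\rho_m(g)\to0$.*

*Proof.* (1) We have $X_n=\Gamma/\Lambda_n$, where $\Lambda_n=x^nR^3\rtimes SL_3(R)$. Since $\alpha^{-1}(\Lambda_n)=\Lambda_{n+1}$, it follows that $I\ell^2(X_n)\cong\ell^2(X_{n+1})$. Hence $I\pi_n\cong\pi_{n+1}$.

Over the local ring $R/x^nR$, the elementary matrices generate a group which is transitive on unimodular vectors. So $\Lambda_n$ has $n+1$ orbits on $X_n$, distinguished by divisibility by $x$. The commutant of $\ell^2(X_n)=1\oplus\pi_1\oplus\dots\oplus\pi_n$ therefore has dimension $n+1$, and each summand is irreducible.

(2) The $j$-th iterate of $y\mapsto y^3$ sends a polynomial $r(y)$ to $r(y^{3^j})$, which is congruent to $r(0)$ modulo $y^m$. Thus $\theta^j(\Gamma_y)\subseteq\Gamma_{y^m}$.

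(3) The assertion for $\rho_m$ holds because $\bigcap_m\Gamma_{y^m}=\{e\}$. For $\pi_n$ it suffices to show that the proportion of points of $X_n$ fixed by $g=(v,a)$ tends to zero. If $a=1$, there are no fixed points for large $n$. Otherwise $a-1$ has a nonzero entry, say of $x$-adic valuation $b$. The corresponding row of the equation $(a-1)w=-v$ leaves at most $2^b$ choices for one coordinate of $w$ once the other two are given. So the proportion is at most $2^{b-n}$. ∎

Let $\mathcal C$ be the class of finite-dimensional representations of $\Gamma$ which have level $x^n$ for some $n$ and have no nonzero invariant vector. It contains $\pi_1$.

**Proposition 3.4.** *If $\sigma\in\mathcal C$, then $\sigma\theta\in\mathcal C$ and $I\sigma\in\mathcal C$, and $\sigma$ has no nonzero subrepresentation of level $y$.*

*Proof.* Suppose that $\sigma$ has level $x^n$. The substitution $y\mapsto y^3$ sends $x$ to $x+x^2+x^3$, so it induces an automorphism of $R/x^nR$. Hence $\theta$ induces an automorphism of the finite group $\Gamma/\Gamma_{x^n}$, and $\sigma\theta\in\mathcal C$.

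The normal subgroup $\Gamma_{x^{n+1}}$ lies in $\Lambda$, and $\alpha$ maps it into $\Gamma_{x^n}$. So $I\sigma$ has level $x^{n+1}$. It has no nonzero invariant vector, by Frobenius reciprocity.

Finally, $x^n\equiv1$ modulo $y$. Thus the translations and elementary matrices with entry $x^n$ generate $\Gamma/\Gamma_y$, and $\Gamma=\Gamma_{x^n}\Gamma_y$. A subrepresentation of $\sigma$ of level $y$ is therefore trivial, hence zero. ∎

## 4. The Algebra and its Approximate Representations

In this section we define $A$ and decide which of the $\pi_n$ and $\rho_m$ occur in its approximate representations.

Let $\varphi$ be a representation of $\Gamma$ in a unital C\*-algebra $D$. Consider the following conditions.

- **(R1)** $\|(\varphi\otimes\bar\sigma)(h)\|\le c$ for every finite-dimensional $\sigma$ of level $y$.
- **(R2)** There is an isometry $t\in D$ with $\varphi(g)t=t\varphi(\theta g)$ for all $g$.
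- **(R3)** There are isometries $r_1,\dots,r_7\in D$ with $\varphi(g)r_j=\sum_ir_i\,\pi_1(g)_{ij}$ for all $g$.
- **(R4)** There are isometries $s_1,\dots,s_8\in D$ with $\varphi(g)s_i=s_{g\cdot i}\,\varphi(g|_i)$ for all $g$.

Each condition is preserved by unital \*-homomorphisms.

**Proposition 4.1.** *There is a nonzero finitely generated unital C\*-algebra $A$ with a representation satisfying* (R1)–(R4).

*Proof.* Let $\varphi$ be the direct sum of countably infinitely many copies of each irreducible member of $\mathcal C$, acting on a Hilbert space $H$. If $\sigma$ has level $y$, then $\varphi\otimes\bar\sigma$ has no nonzero invariant vector, by Proposition 3.4. So (R1) follows from (3.1).

By Proposition 3.4 again, $\varphi\theta$, $1_H\otimes\pi_1$ and $I\varphi$ are countable direct sums of members of $\mathcal C$. Each therefore has an isometric intertwiner into $\varphi$:
$$t:H\to H,\qquad r:H\otimes\mathbb C^7\to H,\qquad s:H\otimes\mathbb C^8\to H.$$
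Let $r_j$ and $s_i$ be the components of $r$ and $s$. The intertwining relations are (R2)–(R4). Let $A$ be generated by $\varphi(W)$ and these sixteen isometries. ∎

**Proposition 4.2.** *Let $D$ act unitally on a Hilbert space $L$, and let $\sigma$ be a representation of $\Gamma$ on $L$ which commutes with $D$. Suppose that $g\mapsto\varphi(g)\sigma(g)$ fixes a nonzero vector.*

1. *If* (R2) *holds, then $g\mapsto\varphi(g)\sigma(\theta g)$ fixes a nonzero vector.*
2. *If* (R4) *holds, then $g\mapsto(\varphi(g)\otimes1)\,I\sigma(g)$ fixes a nonzero vector in $L\otimes\mathbb C^8$.*

*Proof.* Let $\xi$ be the given vector. For (1),
$$\varphi(g)\sigma(\theta g)\,t\xi=t\,\varphi(\theta g)\sigma(\theta g)\xi=t\xi .$$
For (2), put $\eta=\sum_is_i\xi\otimes e_i$. By (3.2),
$$(\varphi(g)\otimes1)\,I\sigma(g)\,\eta=\sum_is_{g\cdot i}\,\varphi(g|_i)\sigma(g|_i)\xi\otimes e_{g\cdot i}=\eta .\qquad∎$$

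Now let $P$ be a nonzero unital C\*-algebra and let $u=(u_g)_{g\in W}$ be a family of unitaries in $P$ with $u_e=1$. For a finite-dimensional representation $\rho$ of $\Gamma$, put
$$N(u,\rho)=\Big\|\frac1{|W|}\sum_{g\in W}u_g\otimes\bar\rho(g)\Big\| .$$
Fix $b$ with $c<b<1$. We say that $\rho$ *occurs* in $u$ if $N(u,\rho)>b$. A direct sum occurs exactly when one of its summands does.

**Theorem 4.3.** *Let $\varphi$ be a representation of $\Gamma$ in an ultraproduct $D=\prod_\omega P_k$ of nonzero unital C\*-algebras. Represent $(\varphi(g))_{g\in W}$ by families of unitaries $u_k=(u_{k,g})$ with $u_{k,e}=1$.*

1. *If* (R1) *and* (R2) *hold, then for almost all $k$ none of the $\rho_m$ occurs in $u_k$.*
2. *If* (R3) *and* (R4) *hold, then $\lim_\omega\inf_nN(u_k,\pi_n)=1$.*

*Proof.* Consider any family of finite-dimensional representations $\sigma_k$ such that $\sigma_k$ occurs in $u_k$ for almost all $k$. No bound is imposed on their dimensions $d_k$. Represent
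$$Q=\prod\nolimits_\omega(P_k\otimes M_{d_k})$$
faithfully and unitally on a Hilbert space $L$. This algebra contains $D$, and it contains the representation $\sigma(g)=(1\otimes\bar\sigma_k(g))_k$, which commutes with $D$. The image of $h$ under the product representation $\varphi\cdot\sigma$ has norm $\lim_\omega N(u_k,\sigma_k)\ge b>c$. By (3.1) there is a nonzero invariant vector, and so
$$\lim\nolimits_\omega N(u_k,\sigma_k)=1 .$$
The same construction applied to the families $\sigma_k\theta$ and $I\sigma_k$ gives $\sigma\theta$ in $Q$ and $I\sigma$ in $Q\otimes M_8$. Thus Proposition 4.2 gives
$$\lim\nolimits_\omega N(u_k,\sigma_k\theta)=1\ \text{ under (R2)},\qquad \lim\nolimits_\omega N(u_k,I\sigma_k)=1\ \text{ under (R4)}.$$

Fix $\delta>0$. We claim that for almost all $k$ the following statements hold simultaneously for **every** $\rho$ which occurs in $u_k$:

- (a) $N(u_k,\rho)>1-\delta$;
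- (b) under (R2), $\rho\theta$ occurs in $u_k$;
- (c) under (R4), $I\rho$ occurs in $u_k$.

Otherwise one of the three statements fails for almost all $k$. Choosing a counterexample $\sigma_k$ for each such $k$ contradicts the corresponding limit above.

(1) There are only finitely many irreducible representations of level $y$. So (R1) implies that, for almost all $k$, no representation of level $y$ occurs in $u_k$. Take such a $k$ for which (b) also holds. If $\rho_m$ occurred in $u_k$, then $\rho_m\theta^j$ would occur for every $j$. This contradicts Proposition 3.3(2).

(2) By (R3), the vector $\sum_jr_j\xi\otimes e_j$ is invariant under $\varphi\otimes\bar\pi_1$, for any vector $\xi$ in a representation of $D$. Hence $\pi_1$ occurs in $u_k$ for almost all $k$. Take such a $k$ for which (a) and (c) also hold. By Proposition 3.3(1) every $\pi_n$ occurs in $u_k$, and so $N(u_k,\pi_n)>1-\delta$ for all $n$. ∎

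## 5. The Main Theorem

In this section we show that the two conclusions of Theorem 4.3 are incompatible with the LLP.

Let $\lambda$ be the regular representation of $\Gamma$ and $L\Gamma$ its von Neumann algebra. Fix a free ultrafilter on $\mathbb N$. Let $\mathcal M_\pi$ and $\mathcal M_\rho$ be the tracial ultraproducts of the matrix algebras which carry the $\pi_n$ and the $\rho_m$. By Proposition 3.3(3), the assignments $\lambda(g)\mapsto(\pi_n(g))_n$ and $\lambda(g)\mapsto(\rho_m(g))_m$ extend to trace-preserving embeddings
$$L\Gamma\subseteq\mathcal M_\pi,\qquad L\Gamma\subseteq\mathcal M_\rho .$$

**Proposition 5.1.** *For each $\varepsilon>0$ there is a $\delta>0$ with the following property. If $u$ is a family in $P$ as in §4 and $N(u,\pi_n)>1-\delta$ for all $n$, then there is a ucp map $\Psi:P\to L\Gamma$ with*
$$\|\Psi(u_g)-\lambda(g)\|_{\rm tr}\le\varepsilon\qquad(g\in W).\tag{$*$}$$

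*Proof.* Represent $P$ faithfully and unitally on an infinite-dimensional Hilbert space $L$. Fix $n$, write $\pi=\pi_n$, and let $d$ be its dimension.

Choose a unit vector $\xi$ such that the average $\zeta$ of the unit vectors $\xi_g=(u_g\otimes\bar\pi(g))\xi$ has norm greater than $1-\delta$. Then
$$\sum_{g\in W}\|\xi_g-\zeta\|^2=|W|(1-\|\zeta\|^2)\le2|W|\delta .$$
Since $\xi_e=\xi$, we get $\|\xi_g-\xi\|\le\eta$, where $\eta=2\sqrt{|W|\delta}$. Regard $\xi$ as an operator $T:\mathbb C^d\to L$. Then
$$\|T\|_2=1,\qquad\|u_gT-T\pi(g)\|_2\le\eta .$$

The trace norm of $T^*T-\pi(g)^*T^*T\pi(g)$ is at most $2\eta$. The Powers–Størmer inequality gives
$$\big\|\,|T|-\pi(g)^*|T|\pi(g)\big\|_2\le\sqrt{2\eta}.$$
Write $|T|=a1+T_0$, with $a\ge0$ and $T_0$ of trace zero. As $\pi$ is irreducible, conjugation by $\pi$ fixes no nonzero matrix of trace zero. So (3.1) gives $(1-c)\|T_0\|_2\le\sqrt{2\eta}$. Since $a^2d+\|T_0\|_2^2=1$, it follows that
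$$\big\|\,|T|-d^{-1/2}1\big\|_2\le2\|T_0\|_2\le\frac{2\sqrt{2\eta}}{1-c}.$$

Choose an isometry $V:\mathbb C^d\to L$ with $T=V|T|$, and put $\psi_n=V^*(\cdot)V$. Then
$$\|\psi_n(u_g)-\pi(g)\|_{\rm tr}\le d^{-1/2}\|u_gV-V\pi(g)\|_2\le\eta+\frac{4\sqrt{2\eta}}{1-c}.$$
This bound does not depend on $n$ or $P$, and it is at most $\varepsilon$ for small $\delta$. Let $\Psi$ be the map $(\psi_n)_n:P\to\mathcal M_\pi$ followed by the trace-preserving conditional expectation onto $L\Gamma$. ∎

**Proposition 5.2.** *Suppose that $P$ has the LLP, that $0<\varepsilon<(1-b)/2$, and that some ucp map $\Psi:P\to L\Gamma$ satisfies $(*)$. Then some $\rho_m$ occurs in $u$.*

*Proof.* Regard $\Psi$ as a map into $\mathcal M_\rho$, which is a quotient of a product of matrix algebras. By the LLP it has a ucp lifting $(\psi_m)_m$ on the operator system spanned by the $u_g$ and their adjoints. For some $m$,
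$$\|\psi_m(u_g)-\rho_m(g)\|_{\rm tr}\le2\varepsilon\qquad(g\in W).$$
Apply the contraction $\psi_m\otimes\mathrm{id}$, and then the state $a\otimes\bar a'\mapsto\operatorname{tr}(aa'^*)$. This gives
$$N(u,\rho_m)\ge\frac1{|W|}\sum_{g\in W}\operatorname{Re}\operatorname{tr}\big(\psi_m(u_g)\rho_m(g)^*\big)\ge1-2\varepsilon>b .\qquad∎$$

We can now prove the main theorem.

**Theorem 5.3.** *Let $A$ be the algebra of Proposition 4.1. Every \*-homomorphism from $A$ to an ultraproduct of C\*-algebras with the LLP is zero.*

*Proof.* Suppose that $\Phi:A\to\prod_\omega P_k$ is nonzero. Represent $\Phi(1)$ by projections $p_k$, almost all of which are nonzero. By Proposition 2.1(1) we may replace $P_k$ by $p_kP_kp_k$, and so assume that $\Phi$ is unital.

Then $\Phi\varphi$ satisfies (R1)–(R4). Choose families $u_k$ as in Theorem 4.3. Fix $0<\varepsilon<(1-b)/2$, and take $\delta$ from Proposition 5.1. By Theorem 4.3 there is an index $k$ such that $N(u_k,\pi_n)>1-\delta$ for all $n$, while no $\rho_m$ occurs in $u_k$. This contradicts Propositions 5.1 and 5.2. ∎

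The proof uses only the group law and (R1)–(R4), which form a countable list of relations among unitaries and isometries. Hence there are finitely many of them, and a tolerance $\varepsilon_0>0$, such that no nonzero unital C\*-algebra with the LLP satisfies those relations to within $\varepsilon_0$. Otherwise an ultraproduct of such algebras would satisfy the whole list.

**Remark 5.4.** Property (T) was used to obstruct liftings by Wassermann [24]. The comparison of separated sequences of representations with a common limiting distribution goes back to Junge and Pisier [11]. Manuilov and Thomsen [15] used the persistence of the spectral gap in asymptotic representations. Relation (R4) is the self-similarity relation of Nekrashevych [16]. Proper endomorphisms of Kazhdan groups appear in the recent counterexamples to approximation problems; compare [17, 18]. The step added here is to force one sequence and exclude another in the same algebra.

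## 6. Inductive Limits

In this section we draw the consequences for inductive limits. The connecting maps are arbitrary.

**Theorem 6.1.** *If a C\*-algebra $D$ receives a nonzero \*-homomorphism from $A$, then $D$ is not homotopy equivalent to any inductive limit of C\*-algebras with the LLP. There is such a $D$ which is separable, unital, simple, purely infinite, and $KK$-equivalent to zero.*

*Proof.* A homotopy equivalence does not annihilate a nonzero projection. So any algebra homotopy equivalent to $D$ also receives a nonzero \*-homomorphism from $A$. Apply Proposition 2.2 and Theorem 5.3. For the last assertion take $A_0\otimes\mathcal O_2$, where $A_0$ is a simple quotient of $A$. ∎

For an exact example we need only half of Theorem 4.3. Let
$$G=\langle\,\Gamma,t\mid t^{-1}gt=\theta(g),\ g\in\Gamma\,\rangle .$$
This is an extension of $\mathbb Z$ by a group which is linear over the field $\bigcup_j\mathbb F_2(y^{1/3^j})$. Linear groups are exact [9], and exactness is preserved by crossed products by $\mathbb Z$. So $C_r^*(G)$ is exact.

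**Theorem 6.2.** *The algebra $C_r^*(G)$ is not an inductive limit of C\*-algebras with the LLP.*

*Proof.* Let $\varphi$ be the inclusion of $\Gamma$ in $C^*_r(G)$. It satisfies (R2) by the definition of $G$. It satisfies (R1) because $\varphi\otimes\bar\sigma$ is a multiple of the regular representation of the infinite group $\Gamma$.

Suppose that $C_r^*(G)=\varinjlim P_k$, where each $P_k$ has the LLP. Take $\Phi$ and $\iota_k$ as in Proposition 2.2. If projections $p_k$ represent $\Phi(1)$, then $\iota_k(p_k)=1$ for almost all $k$. After passing to corners we may therefore assume that $\Phi$ and the $\iota_k$ are unital.

Choose families $u_k$ representing $\Phi\varphi$. By Theorem 4.3(1), for almost all $k$ no $\rho_m$ occurs in $u_k$. Let $\Psi_k$ be $\iota_k$ followed by the conditional expectation $C_r^*(G)\to C_r^*(\Gamma)\subseteq L\Gamma$. Then $\lim_\omega\Psi_k(u_{k,g})=\lambda(g)$ in norm. This contradicts Proposition 5.2. ∎

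**Remark 6.3.** Blackadar [3] asked whether every separable C\*-algebra is an inductive limit of semiprojective C\*-algebras. We do not settle this, because we do not know whether semiprojectivity implies the LLP. The theorems above show that the two questions cannot both have affirmative answers.

## 7. Suspensions, the Milnor Sequence, and the UCT

In this section we show that approximation is always possible after one suspension, and we apply this to bivariant K-theory.

**Theorem 7.1.** *For every separable C\*-algebra $D$, the suspension $SD$ is the inductive limit of a sequence of separable C\*-algebras with the LP, with surjective connecting maps.*

*Proof.* An ideal in such a limit is the limit of its inverse images, and these have the LP by Proposition 2.1(2). So it suffices to treat
$$(SD)^+=\{f\in C(\mathbb T,D):f(1)\in\mathbb C1\}$$
for unital $D$.

*The system.* Let $a=(a_1,a_2,\dots)$ be self-adjoint contractions generating $D$. Let $p$ be a noncommutative polynomial in $X_1,X_2,\dots$ with coefficients in $\mathbb Q+i\mathbb Q$, and put $m=\max(1,\deg p)$. Form the homogeneous polynomial $\tilde p(X_0,X)$ by multiplying each monomial of degree $j$ on the left by $X_0^{m-j}$.

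For a unitary $u$ and self-adjoint elements $x=(x_1,x_2,\dots)$, put $k=|1-u|$. Consider the self-adjoint expressions
$$[u,x_i]^*[u,x_i],\qquad\tilde p(k,x)^*\tilde p(k,x)-\|p(a)\|^2k^{2m},$$
and enumerate them as $f_1,f_2,\dots$. Let $P_n$ be the universal unital C\*-algebra generated by a unitary $u$ and self-adjoint elements $x_i$, subject to
$$\|x_i\|\le2\quad\text{for all }i,\qquad f_j(u,x)\le1/n\quad\text{for }j\le n .$$

There are surjections $P_n\to P_{n+1}$, and the limit $P_\infty$ is universal for the relations $f_j\le0$. The functions $u(z)=z$ and $x_i(z)=|1-z|a_i$ define a surjection $P_\infty\to(SD)^+$.

In an irreducible representation of $P_\infty$ the unitary $u$ is a scalar $z$. If $z=1$, then every $x_i$ vanishes. Otherwise $\|p(x/|1-z|)\|\le\|p(a)\|$ for all $p$, so $x/|1-z|$ defines a representation of $D$. Thus every irreducible representation factors through $(SD)^+$, and $P_\infty\cong(SD)^+$.

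*A homotopy.* Fix $n$ and write $P=P_n$. For $0\le\tau\le1$ put $\tau'=\sqrt{1-\tau^2}$, and define unitaries in $M_2(P)$ by
$$O_\tau=\begin{pmatrix}\tau&\tau'\\-\tau'&\tau\end{pmatrix},\qquad w_\tau=\begin{pmatrix}\tau u&\tau'\\-\tau'&\tau u^*\end{pmatrix}O_\tau^{-1}.$$
Then $w_\tau-1=\tau\operatorname{diag}(u-1,u^*-1)\,O_\tau^{-1}$. It follows that
$$|1-w_\tau|=\tau k\otimes1,\qquad\|[w_\tau,\tau x_i\otimes1]\|=\tau^2\|[u,x_i]\| .$$
By homogeneity,
$$f_j(w_\tau,\tau x\otimes1)\le\tau^2/n\qquad(j\le n).$$
So $u\mapsto w_\tau$, $x_i\mapsto\tau x_i\otimes1$ defines a continuous path of unital \*-homomorphisms $\beta_\tau:P\to M_2(P)$. We have $w_0=1$, and the upper left corner of $\beta_1$ is the identity map of $P$.

*The lifting.* Choose a surjection $q:B\to P$ with $B=C^*(F_\infty)$, and let $J$ be its kernel. Fix $0<\mu<1$. Lift $(w_\tau)_{0\le\tau\le\mu}$ to a continuous path $\hat w$ of unitaries in $M_2(B)$ starting at 1. Lift each $x_i$ to a self-adjoint $b_i$ of norm at most 2, and put $\hat x_i(\tau)=\tau b_i\otimes1$. Since $f_j(1,0)=0$, for $j\le n$ the positive part of $f_j(\hat w,\hat x)-\mu^2/n$ belongs to $C_0((0,\mu])\otimes M_2(J)$.

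Let $(e_l)$ be an approximate unit of $J$ which is quasicentral in $B$. Its class $\mathbf e$ in $\prod_lM_2(B)/\bigoplus_lM_2(B)$ commutes with $M_2(B)$, and $(1-\mathbf e)M_2(J)=0$. Hence
$$\Theta(f\otimes z)=f\big(\mu(1-\mathbf e)\big)\,z$$
defines a \*-homomorphism on $C([0,\mu])\otimes M_2(B)$ which annihilates $C_0((0,\mu])\otimes M_2(J)$. Therefore
$$f_j(\Theta\hat w,\Theta\hat x)\le\mu^2/n<1/n\qquad(j\le n).$$

Represent $\Theta\hat w$ by a sequence of unitaries, and each $\Theta\hat x_i$ by a sequence of self-adjoint elements of norm at most 2. There are only finitely many inequalities, so for large $l$ the $l$-th terms define a unital \*-homomorphism $\sigma_l:P\to M_2(B)$. Since $q(e_l)=0$, the maps $q\sigma_l$ converge to $\beta_\mu$ on the generators, and hence pointwise.

Take upper left corners and let $\mu\to1$. This exhibits the identity map of $P$ as a pointwise limit of maps with ucp liftings to $B$. By Arveson's theorem $q$ has a ucp section. Since $B$ has the LP, so does $P$. ∎

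**Corollary 7.2.** *Write $SD=\varinjlim P_n$ as in Theorem 7.1. For every separable $B$ there is an exact sequence*
$$0\to\varprojlim{}^1KK_{*+1}(P_n,B)\to E_*(SD,B)\to\varprojlim KK_*(P_n,B)\to0 .$$

*Proof.* With $E$ in place of $KK$, this is the Milnor sequence for an inductive limit in the first variable [8, Chapter 7]. The LP is preserved by tensoring with a separable nuclear algebra [12]. So all asymptotic morphisms and homotopies defining $E_*(P_n,B)$ may be taken completely positive and contractive. Such asymptotic morphisms compute $KK_*(P_n,B)$ [10]. ∎

**Theorem 7.3.** *There is a separable C\*-algebra with the LP which does not satisfy the UCT.*

*Proof.* Let $D=C^*(\Gamma)$ and write $SD=\varinjlim P_n$ as in Theorem 7.1. By (3.1), the point 1 is isolated in the spectrum of $h$. Let $p\in D\otimes_{\max}D$ be the image of its spectral projection under $g\mapsto g\otimes g$. The $\pi_i$ are irreducible and have distinct dimensions, so $(\pi_i\otimes\bar\pi_j)(p)$ has rank $\delta_{ij}$.

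Maximal tensor products and K-theory commute with inductive limits. Hence for some $n$ the class
$$[p]\in K_0(D\otimes_{\max}D)\cong K_1(SD\otimes_{\max}D)$$
comes from a class $z\in K_1(P_n\otimes_{\max}D)$. The maps $P_n\to SD$, $\pi_i$ and $\bar\pi_j$ induce homomorphisms
$$\chi_{ij}:K_1(P_n\otimes_{\max}D)\to\mathbb Z,\qquad\chi_{ij}(z)=\delta_{ij}.$$

Suppose that $P_n$ satisfies the UCT. Then it is $KK$-equivalent to a commutative algebra [19], and $KK$-equivalences are preserved by $-\otimes_{\max}D$. By the Künneth theorem [20], a nonzero multiple of $z$ is a finite sum of exterior products of classes in $K_*(P_n)$ and $K_*(D)$. On each such product the matrix $(\chi_{ij})$ has rank at most one. The infinite identity matrix would thus have finite rank, a contradiction. ∎

**Remark 7.4.** The homogeneous relations in Theorem 7.1 follow the treatment of cones by Loring and Shulman [14]. Enders and Shulman [6] proved the LP for soft tori, and the lifting of homotopies by quasicentral approximate units is developed by Shulman [22]. What is needed for suspensions is a rotation $w_\tau$ which contracts the generators without increasing the error in any relation. Carrión [4] obtains a Milnor sequence for E-theory from shape systems; the feature of Corollary 7.2 is that its terms are ordinary Kasparov groups.
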